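\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[matrix,arrow]{xy}
\numberwithin{equation}{section}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemm}[equation]{Lemma}
\newtheorem{coro}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[equation]{Remark}
\def\Q{\mathbf Q}\def\Z{\mathbf Z}\def\O{\mathscr O}\def\G{\mathscr G}
\def\CC{\mathscr C}\def\DD{\mathscr D}\def\HH{\mathscr H}\def\LL{\mathscr L}
\def\Hom{\operatorname{Hom}}\def\Spec{\operatorname{Spec}}
\def\Ind{\operatorname{Ind}}\def\dR{\mathrm{dR}}

\begin{document}
\title{Isospectral Mumford curves and their $p$-adic Tate modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a torsion-free cocompact lattice of $\mathrm{PGL}_2(\Q_p)$, $p\geq5$, arithmetic or not. We attach to $\Gamma$ a zeta function on the space of $2$-dimensional representations of the Galois group of $\Q_p$. It governs the $p$-adic cohomology of the Drinfeld coverings of the Mumford curve of $\Gamma$, and it depends only on $L^2(\Gamma\backslash \mathrm{PGL}_2(\Q_p))$. We deduce a non-archimedean counterpart, for Tate modules, of the conjecture of Prasad and Rajan on isospectral Riemann surfaces.
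\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
Let $p\geq5$ be a prime, $\G$ the absolute Galois group of $\Q_p$, $\varepsilon$ the cyclotomic character and $C$ the completion of $\overline\Q_p$. Put $G=\mathrm{PGL}_2(\Q_p)$. A \emph{lattice} is a discrete, torsion-free, cocompact subgroup of $G$. Two lattices $\Gamma,\Gamma'$ are \emph{isospectral} if the complex representations $L^2(\Gamma\backslash G)$ and $L^2(\Gamma'\backslash G)$ are isomorphic.

Prasad and Rajan \cite{PR} conjectured that isospectral compact Riemann surfaces have isogenous Jacobians, up to an automorphism of $\mathbf C$, and they checked this on the examples of Sunada and Vign\'eras. A lattice of $G$ also uniformizes a curve, and one can ask what its spectrum knows about the Jacobians of this curve and of its natural coverings. For congruence lattices, Hecke operators away from $p$ give access to the answer. A general lattice has no such operators. We show that nevertheless:

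$\bullet$ the Tate modules of these Jacobians are built from $2$-dimensional representations of $\G$,

$\bullet$ the spectrum determines the Hodge filtrations of these representations.

The second point is not formal. The smooth representations of $G$ which contribute to the Jacobians are discrete series. They do not see Hodge filtrations, and their multiplicities are essentially given by the genus. The information has to be brought over from the principal series.

\subsection{Mumford curves and their Drinfeld coverings}
A lattice $\Gamma$ is free, of some rank $g\geq2$. Let:

$\bullet$ $\Omega=\mathbf P^1-\mathbf P^1(\Q_p)$, and $X_\Gamma=\Gamma\backslash\Omega$, a proper curve of genus $g$,

$\bullet$ $Q:\Gamma^{\rm ab}\times\Gamma^{\rm ab}\to\Q_p^*$ be its period pairing \cite{MD},

$\bullet$ $D$ be the quaternion division algebra over $\Q_p$, $\varpi_D$ a uniformizer of $D$, and $\Delta_n=D^*/\Q_p^*(1+\varpi_D^n\O_D)$ for $n\geq1$,

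$\bullet$ $Y_n$ be the quotient of the $n$-th Drinfeld covering of $\Omega$ by the centre of $D^*$, and $X_{\Gamma,n}=\Gamma\backslash Y_n$.

The form $v_p(Q)$ is positive definite, and we put $\LL_\Gamma=v_p(Q)^{-1}\log Q$, where $\log p=0$. The rational Tate module of the Jacobian of $X_\Gamma$ is the extension of $\Q_p^g$ by $\Q_p(1)^g$ of class $Q$. After extending scalars, it is therefore a successive extension of semistable representations of dimension $2$, whose $\LL$-invariants are the eigenvalues of $\LL_\Gamma$.

The curve $X_{\Gamma,n}$ is defined over $\Q_p$. Over $C$ it is an \'etale $\Delta_n$-covering of $X_\Gamma$. We write $H_n(\Gamma)$ for the \emph{cuspidal part} of $H^1_{\text{\'et}}(X_{\Gamma,n,C},\overline\Q_p(1))$, that is, the sum of the isotypic components for the irreducible representations of $\Delta_n$ of dimension $>1$. The remaining components come from Mumford curves.

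\begin{theo}\label{main}
Let $\Gamma$ and $\Gamma'$ be isospectral lattices.

{\rm (i)} $\LL_\Gamma$ and $\LL_{\Gamma'}$ have the same characteristic polynomial.

{\rm (ii)} For every $n$, the $\G\times\Delta_n$-representations $H_n(\Gamma)$ and $H_n(\Gamma')$ have the same semisimplification.
\end{theo}

\begin{rema}
The theorem concerns Tate modules, up to extensions. We do not prove that the Jacobians are isogenous, nor the converse of the theorem, and we say nothing about the original conjecture of \cite{PR}. We have not seen its $p$-adic form stated in print.
\end{rema}

\subsection{The zeta function of a lattice}
Let $L$ be a finite extension of $\Q_p$, with ring of integers $\O$. We enlarge $L$ whenever convenient; all our constructions commute with this.

A \emph{parameter} is an absolutely irreducible $2$-dimensional $L$-representation $V$ of $\G$ with determinant $\varepsilon$. To a parameter one attaches:

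$\bullet$ the ring $R_V\cong L[[t_1,t_2,t_3]]$ of its deformations with determinant $\varepsilon$,

$\bullet$ a unitary Banach representation $\Pi(V)$ of $G$ \cite{Co,CDP}.

We call $V$ \emph{supercuspidal} if it is de Rham with weights $0,1$ and its Weil--Deligne representation is irreducible. The Langlands and Jacquet--Langlands correspondences then give a representation $\mathrm{JL}(V)$ of $D^*/\Q_p^*$, of dimension $>1$.

Write $\CC=\CC_\Gamma$ for the Banach space of continuous functions $\Gamma\backslash G\to L$. The zeros of Selberg's zeta function describe the spectrum of a Riemann surface. Here is the analogous statement for $\CC$.

\begin{theo}\label{zeta}
To each lattice $\Gamma$ and parameter $V$ one can attach a nonzero element $Z_{\Gamma,V}\in R_V$, well defined up to a unit, with the following properties.

{\rm (i)} $\Pi(V)$ embeds in $\CC_\Gamma$ if and only if $Z_{\Gamma,V}$ is not a unit.

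{\rm (ii)} The parameters for which this happens have finitely many semisimplified reductions. In the irreducible locus of each of the corresponding pseudo-deformation spaces, they form a Zariski closed subset of pure codimension $1$.

{\rm (iii)} If $\Gamma$ and $\Gamma'$ are isospectral, then $Z_{\Gamma,V}=Z_{\Gamma',V}$ up to a unit, for all $V$.
\end{theo}

The link with the coverings is a statement of Fontaine--Mazur type.

\begin{theo}\label{jac}
The irreducible constituents of the $\G$-module $H_n(\Gamma)$ are exactly the supercuspidal parameters $V$ such that $\mathrm{JL}(V)$ factors through $\Delta_n$ and $Z_{\Gamma,V}$ is not a unit. Such a $V$ occurs only in the $\mathrm{JL}(V)$-isotypic component, with a multiplicity which depends only on $V$ and $Z_{\Gamma,V}$.
\end{theo}

Th.~\ref{zeta}\,(iii) and th.~\ref{jac} together give th.~\ref{main}\,(ii). Part (i) is proved in \S\ref{S4}.

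\subsection{The proofs}
Paškūnas' theory \cite{Pa} turns $\CC$ into a module over $R_V$. Since $\Gamma$ is free, this module has projective dimension $\leq1$, and $Z_{\Gamma,V}$ is the determinant of a presentation. Multiplicities of smooth representations become intersection numbers with the divisor of $Z_\Gamma$. The principal series give a Zariski dense set of points on this divisor, so they determine it.

To reach the Jacobians we use the description of the cohomology of the Drinfeld tower by Colmez, Dospinescu and Nizio{\l} \cite{CDN} and by Dospinescu and Le~Bras \cite{DL}. As in \cite{CDN}, one passes from locally analytic to unitary representations by taking $G$-bounded vectors. A vector fixed by a lattice is automatically $G$-bounded.

For arithmetic groups, the description of completed cohomology by the $p$-adic Langlands correspondence goes back to Emerton \cite{Em2}; see \cite{GN} for a formulation with projective envelopes. The use of such envelopes to compute multiplicities comes from \cite{Pa2}. Our density argument is a version of the capture arguments of \cite{CDP,EP}. The computation in \S\ref{S4} is a determinantal form of the formula of Greenberg and Stevens \cite{GS}, whose analogue for eigenforms on definite quaternion algebras is in \cite{BDI}.

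\section{The $p$-adic local Langlands correspondence}
This section lists the results of representation theory that we use.

\subsection{Smooth vectors}
Let $B$ be the upper triangular subgroup of $G$ and $N_0=\left(\begin{smallmatrix}1&\Z_p\\0&1\end{smallmatrix}\right)$. We identify the diagonal torus with $\Q_p^*$ by $a\mapsto\left(\begin{smallmatrix}a&0\\0&1\end{smallmatrix}\right)$. The operator $U=\sum_{b=0}^{p-1}\left(\begin{smallmatrix}p&b\\0&1\end{smallmatrix}\right)$ acts on $N_0$-invariants.

Let $\pi$ be an irreducible smooth principal series, obtained by normalized induction from $\chi\otimes\chi^{-1}$. On $\pi^{N_0}$ the operator $U$ has two nonzero eigenvalues, with product $p$. We call $\pi$ \emph{ordinary} if one of them is a unit, and \emph{wild} if $\chi$ is nontrivial on $1+p\Z_p$.

\begin{theo}\label{LLC}
{\rm (i) (\cite{Co}, \cite[th.~1.3]{CDP})} Let $V$ be a parameter. The space $\pi_V$ of smooth vectors of $\Pi(V)$ is nonzero if and only if $V$ is de Rham with weights $0,1$. It is then the representation attached to $V$ by the classical correspondence. As $V$ is irreducible, $\pi_V$ is either supercuspidal or an irreducible non-ordinary principal series.

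{\rm (ii) (\cite{BB})} Let $\pi$ be a wild principal series whose two $U$-eigenvalues have positive valuation. Then $\pi=\pi_V$ for a unique parameter $V$, and $\Pi(V)$ is the universal unitary completion of $\pi$.
\end{theo}

\subsection{Blocks}
Let $\mathfrak C$ be the category of Pontryagin duals of smooth, locally admissible, $\O$-torsion representations of $G$. It is a product of blocks. Over a large enough $L$, each block corresponds to a semisimple residual representation $\bar\rho$ of dimension $2$.

Fix finitely many blocks. Let $P$ be the sum of the projective envelopes of their simple objects, and $E=\mathrm{End}(P)$. Let $R$ be the product of the pseudo-deformation rings, with determinant $\varepsilon$, of the corresponding $\bar\rho$. A parameter with one of these reductions defines a closed point of $\Spec R[1/p]$, again written $V$, with maximal ideal $\mathfrak m_V$. These points are the closed points of an open subset, the \emph{irreducible locus}.

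\begin{theo}[Paškūnas {\cite[\S1, cor.~5.18, \S11]{Pa}}; see also \cite{PT}]\label{Pas}
\leavevmode

{\rm (i)} The functor $\Hom(P,-)$ identifies the product of the chosen blocks with the category of pseudocompact right $E$-modules. The centre of $E$ is $R$, and $E$ is a finite $R$-module.

{\rm (ii)} The dual of a projective object of $\mathfrak C$ is injective among all smooth $\O$-torsion representations.

{\rm (iii)} If $V$ lies in the irreducible locus, the completion of $R[1/p]$ at $V$ is $R_V$, and $E\otimes_RR_V\cong \mathrm M_d(R_V)$ for some $d\geq1$. The Banach representation which corresponds to the simple module of this algebra is $\Pi(V)$.
\end{theo}

In particular $R$ acts functorially on the admissible unitary Banach representations in these blocks, and it acts on $\Pi(V)$ through the point $V$.

By Morita equivalence, a finite $E$-module $N$, left or right, gives a finite $R_V$-module $N_V$ with $N\otimes_RR_V\cong N_V^{\,d}$. This construction is exact and turns $\otimes_E$ into $\otimes_{R_V}$.

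\subsection{Ordinary parts}
Let $\Gamma$ be a lattice and $\CC^\infty\subset\CC$ the space of locally constant functions. The representation $\CC^\infty$ is admissible. It is defined over $\Q$ and unitary over $\mathbf C$, hence semisimple. Isospectral lattices have isomorphic $\CC^\infty$.

Let $\HH$ be the Pontryagin dual of the $U$-ordinary part of $\CC^\infty(\Gamma\backslash G,L/\O)^{N_0}$. It carries an action of $\Q_p^*$, in which $p$ acts by $U$. Put $\Lambda=\O[[1+p\Z_p]]$. The following facts are Hida's theory \cite{Hi}, in the form given in \cite{Em1}; they do not use arithmeticity.

$\bullet$ $\HH$ is finite over $\Lambda$. It is a direct summand of $\O[[\Gamma\backslash G/N_0]]$, and $1+p\Z_p$ acts freely on $\Gamma\backslash G/N_0$. So $\HH$ is free over $\Lambda$; let $h$ be its rank.

$\bullet$ The fibre of $\HH[1/p]$ at a character $\psi$ of $\Z_p^*$ of finite order is dual to the slope zero part of the $\psi$-eigenspace of $(\CC^\infty)^{N_0}$. In particular an ordinary principal series has multiplicity $\leq h$ in $\CC^\infty$.

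$\bullet$ If $W$ is a finite-dimensional unitary representation of $\Q_p^*$, then
\begin{equation}\label{adj}
\Hom_G(\Ind_{\bar B}^GW,\CC)=\Hom_{\Q_p^*}(W,\HH^*).
\end{equation}
Here $\Ind_{\bar B}^G$ is the continuous unnormalized induction from the opposite Borel subgroup, and $^*$ denotes the continuous $L$-dual.

\section{The zeta function of a lattice}
\subsection{Measures on $\Gamma\backslash G$}
Let $\DD=\O[[\Gamma\backslash G]]$. It is the Pontryagin dual of the admissible representation $J=\CC^\infty(\Gamma\backslash G,L/\O)$, and $\CC=\DD^*$. Every compact open subgroup $K$ of $G$ acts freely on $\Gamma\backslash G$, so $\DD$ is finite free over $\O[[K]]$.

The socle of $J$ has finite length, so $\DD$ lies in finitely many blocks. We include these among the chosen blocks, together with those of any other lattice or parameter under discussion. Put
$$\mathscr M=\Hom(P,\DD).$$
It is a finite $E$-module, and it has the same annihilator in $R$ as $\DD$ and $\CC$. By th.~\ref{Pas}, for every parameter $V$,
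\begin{equation}\label{eig}
\CC[\mathfrak m_V]\cong\Pi(V)^{\oplus r},\qquad r=\dim_L\mathscr M_V/\mathfrak m_V\mathscr M_V .
\end{equation}

\begin{prop}\label{res}
There is an exact sequence $0\to P_1\to P_0\to\DD\to0$ in which $P_0$ and $P_1$ are direct summands of finite powers of $P$.
\end{prop}
\begin{proof}
As $\Gamma$ is free, we have an $\O$-split exact sequence
$$0\to\O[\Gamma]^g\to\O[\Gamma]\to\O\to0.$$
Apply $\Hom_\O(-,L/\O)$ and take torsion submodules. This gives an injective resolution of length $1$ of $L/\O$ in the category of $\O$-torsion $\Gamma$-modules.

Smooth induction from $\Gamma$ to $G$ is exact. It preserves injectives, being right adjoint to restriction. So $J$ has injective dimension $\leq1$ among smooth $\O$-torsion representations.

Choose a surjection $P_0\to\DD$ with $P_0$ a finite power of $P$, and let $P_1$ be its kernel. The dual of $P_0$ is injective by th.~\ref{Pas}\,(ii), hence so is the dual of $P_1$. Thus $\Hom(P,P_1)$ is a projective $E$-module. It is finite because $E$ is noetherian.
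\end{proof}

\subsection{Density of the principal series}
The ring $R$ acts on each finite-dimensional space $\CC^K$. We write $(\CC^K)_V$ for the generalized eigenspace at $V$, and we use the same notation for other finite-dimensional $R[1/p]$-modules.

\begin{lemm}\label{smooth}
Let $V$ be a parameter with $\pi_V\neq0$. Then
$$\dim(\CC^K)_V=\dim\Hom_G(\pi_V,\CC)_V\cdot\dim\pi_V^K.$$
If $\pi_V$ is a wild principal series, $R$ acts on all of $\Hom_G(\pi_V,\CC)$ through the point $V$.
\end{lemm}
\begin{proof}
Let $\pi$ be smooth and irreducible, with $\Hom_G(\pi,\CC)_V\neq0$. An eigenvector gives an embedding of $\pi$ in $\CC[\mathfrak m_V]$, so $\pi=\pi_V$ by \eqref{eig}. The formula follows, since $\CC^\infty$ is semisimple.

In the second case, every $G$-map $\pi_V\to\CC$ extends to $\Pi(V)$ by th.~\ref{LLC}\,(ii).
\end{proof}

Let $\Sigma\subset\Spec R[1/p]$ be the support of $\mathscr M[1/p]$. Let $\Sigma^{\rm ps}\subset\Sigma$ be the set of points which occur in $\Hom_G(\pi,\CC)$ for some wild principal series $\pi$.

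\begin{prop}\label{dense}
$\Sigma^{\rm ps}$ is Zariski dense in $\Sigma$.
\end{prop}
\begin{proof}
We first show that the sum of the wild principal series in $\CC^\infty$ is dense in $\CC$. Suppose that $L$ contains a primitive $p$-th root of unity $\zeta$. For $m\geq1$, let $K_m$ be the image of $1+p^m\mathrm M_2(\Z_p)$ in $G$, and let $\theta$ be the character
$$\theta(1+p^mX)=\zeta^{X_{11}-X_{22}}$$
of $K_m$. This is a split fundamental stratum. An irreducible smooth representation which contains it has a Jacquet module containing the restriction of $\theta$ to the torus \cite[\S14]{BH}. It is therefore a wild principal series.

For $y\in\Gamma\backslash G$, consider the function equal to $yk\mapsto\theta(k)$ on $yK_m$ and to $0$ elsewhere. By what precedes, it lies in the sum of the wild principal series. It is congruent to the characteristic function of $yK_m$ modulo $\zeta-1$. As $m$ and $y$ vary, these functions span the reduction of the unit ball of $\CC$, so they span a dense subspace.

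Now let $r\in R$ vanish on $\Sigma^{\rm ps}$, and let $\pi\subset\CC$ be a wild principal series. Its $U$-eigenvalues are integral, since $U$ preserves the unit ball.

$\bullet$ If $\pi$ is not ordinary, $r$ kills $\Hom_G(\pi,\CC)$, by th.~\ref{LLC}\,(ii) and lemma~\ref{smooth}.

$\bullet$ If $\pi$ is ordinary, this space has dimension $\leq h$, and $r$ is nilpotent on it.

So $r^{h+1}$ kills a dense subspace of $\CC$, hence kills $\CC$. Therefore $r$ vanishes on $\Sigma$.
\end{proof}

\begin{coro}\label{tors}
For every parameter $V$, the $R_V$-module $\mathscr M_V$ is torsion.
\end{coro}
\begin{proof}
Otherwise $\Sigma$ contains an irreducible component $T$ of $\Spec R[1/p]$ which meets the irreducible locus. By prop.~\ref{dense}, $T$ contains a parameter $V_0\in\Sigma^{\rm ps}$. This parameter is potentially crystalline with weights $0,1$, by \eqref{eig} and th.~\ref{LLC}\,(i). Since $R_{V_0}$ is regular, $T$ is the only component through $V_0$.

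By Kisin \cite{Ki}, the space of framed deformations with the weights, inertial type and determinant of $V_0$ has dimension $4$. Its component through $V_0$ therefore gives infinitely many distinct parameters $V_i\in T$.

The $\pi_{V_i}$ all lie in one Bernstein component, so they have nonzero vectors fixed by a common $K$. By \eqref{eig}, all the $V_i$ occur in $\CC^K$. This is impossible, as $\CC^K$ is finite-dimensional.
\end{proof}

\subsection{Definition of $Z_{\Gamma,V}$}
Apply $\Hom(P,-)_V$ to the sequence of prop.~\ref{res}. We obtain a resolution of $\mathscr M_V$ by two finite free $R_V$-modules, which have the same rank by cor.~\ref{tors}:
\begin{equation}\label{pres}
0\longrightarrow R_V^a\xrightarrow{\ \Phi\ }R_V^a\longrightarrow\mathscr M_V\longrightarrow0 .
\end{equation}
We define
$$Z_{\Gamma,V}=\det\Phi.$$
This element is nonzero. It generates the Fitting ideal of $\mathscr M_V$, so it is well defined up to a unit. Th.~\ref{zeta}\,(i) follows from \eqref{eig}.

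Let $I_\Gamma\subset R[1/p]$ be the Fitting ideal of $\mathscr M[1/p]$. It defines the closed set $\Sigma$, and
\begin{equation}\label{fitt}
I_\Gamma R_V=(Z_{\Gamma,V}^{\,d}).
\end{equation}
The irreducible locus is regular, and \eqref{fitt} shows that $I_\Gamma$ is the ideal of a Cartier divisor on it. This proves th.~\ref{zeta}\,(ii).

\subsection{Multiplicities as intersection numbers}
If an endomorphism $u$ of a module $N$ has kernel and cokernel of finite length, put
$$e(u,N)=\operatorname{length}(\operatorname{Coker}u)-\operatorname{length}(\operatorname{Ker}u).$$
This quantity is additive in exact sequences and under composition.

Let $N^K=P_K$ be the module of Hausdorff $K$-coinvariants of $P$. It does not depend on $\Gamma$. If $\mathfrak r$ is the radical of $R$, then $P/\mathfrak rP$ has finite length by th.~\ref{Pas}\,(i), so its dual is admissible. Hence $N^K/\mathfrak rN^K$ is finite, and $N^K$ is a finite $R$-module by Nakayama's lemma.

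\begin{prop}\label{inter}
For every parameter $V$ and every compact open subgroup $K$,
$$\dim(\CC^K)_V=e(Z_{\Gamma,V},N^K_V).$$
\end{prop}
\begin{proof}
As $\DD$ is free over $\O[[K]]$, the sequence of prop.~\ref{res} stays exact on $K$-coinvariants. We have $(P_i)_K=\Hom(P,P_i)\otimes_EN^K$, and $\DD_K[1/p]$ is dual to $\CC^K$. Tensoring with $R_V$ gives an exact sequence
$$0\longrightarrow(N^K_V)^a\xrightarrow{\ \Phi\ }(N^K_V)^a\longrightarrow(\CC^K)_V^*\longrightarrow0.$$
We conclude by the next lemma.
\end{proof}

\begin{lemm}
Let $N$ be a finite module over a noetherian local ring $A$, and let $\Phi\in\mathrm M_a(A)$. If $N^a/\Phi N^a$ has finite length, then $e(\Phi,N^a)$ and $e(\det\Phi,N)$ are defined and equal.
\end{lemm}
\begin{proof}
The hypothesis says that $\det\Phi$ is invertible on the support of $N$ away from the closed point. So both quantities are defined, and this support has dimension $\leq1$.

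By additivity we may assume that $N=A/\mathfrak q$ with $\mathfrak q$ prime. If $\mathfrak q$ is maximal, both sides vanish. Otherwise $A/\mathfrak q$ is a domain of dimension $1$, and the equality is \cite[lemma A.2.6]{Fu}.
\end{proof}

\subsection{Proof of th.~\ref{zeta}\,(iii)}
Let $\Gamma$ and $\Gamma'$ be isospectral. By \eqref{fitt} and the factoriality of $R_V$, it suffices to show that $I_\Gamma$ and $I_{\Gamma'}$ define the same divisor on the irreducible locus.

Let $T$ be a prime divisor, with multiplicities $c$ and $c'$ in these two divisors. By symmetry we may assume $c>0$. By prop.~\ref{dense}, there is a parameter $V\in T\cap\Sigma^{\rm ps}$ which lies on no other component of either divisor. Let $f$ be a local equation of $T$ at $V$. Up to units,
$$Z_{\Gamma,V}^{\,d}=f^c,\qquad Z_{\Gamma',V}^{\,d}=f^{c'}.$$

The representation $\pi_V$ is a wild principal series occurring in $\CC_\Gamma^\infty$. Let $m>0$ be its multiplicity, which is also its multiplicity in $\CC^\infty_{\Gamma'}$. Choose $K$ with $\pi_V^K\neq0$. Lemma~\ref{smooth} and prop.~\ref{inter} give
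$$c\cdot e(f,N^K_V)=d\,m\dim\pi_V^K=c'\cdot e(f,N^K_V).$$
The middle term is nonzero, so $c=c'$. \qed

\begin{rema}
The proof uses only the multiplicities of the wild non-ordinary principal series. Conversely, lemma~\ref{smooth} and prop.~\ref{inter} show that the zeta function determines these multiplicities.
\end{rema}

\section{Cohomology of the coverings}
Fix an irreducible representation $\rho$ of $\Delta_n$ of dimension $>1$, and write $W[\rho]=\Hom_{\Delta_n}(\rho,L\otimes_{\Q_p}W)$. Let:

$\bullet$ $\pi$ be the supercuspidal representation of $G$ which corresponds to $\rho$,

$\bullet$ $M$ be the associated $(\varphi,\G)$-module, of rank $2$ and slope $\frac12$, normalized as in \cite{CDN},

$\bullet$ $M_\dR=(C\otimes_{\Q_p^{\rm nr}}M)^\G$, an $L$-space of dimension $2$,

$\bullet$ $X^+=(\mathrm B^+_{\rm cris}\otimes_{\Q_p^{\rm nr}}M)^{\varphi=p}$, with its natural map $\theta:X^+\to C\otimes M_\dR$.

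By \cite{CF}, each line $\ell\subset M_\dR$ gives an exact sequence
\begin{equation}\label{CF}
0\to V_\ell\to X^+\to C\otimes(M_\dR/\ell)\to0 .
\end{equation}
The map $\ell\mapsto V_\ell$ is a bijection onto the set of supercuspidal parameters $V$ with $\mathrm{JL}(V)=\rho$, and $\pi_{V_\ell}=\pi$.

\subsection{The cohomology of $Y_n$}
Write $\O[\rho]$ and $\Omega^1[\rho]$ for the $\rho$-parts of the functions and differential forms on $Y_n$ over $\Q_p$. Put $H[\rho]=H^1_{\text{pro\'et}}(Y_{n,C},\Q_p(1))[\rho]$.

\begin{theo}\label{CDN}
{\rm (i) (\cite[th.~0.8]{CDN})} There is a commutative diagram of Fr\'echet representations of $G\times\G$, with exact rows,
$$\xymatrix@R=.5cm@C=.5cm{
0\ar[r]&C\widehat\otimes\O[\rho]\ar[r]\ar@{=}[d]&H[\rho]\ar[r]\ar[d]&X^+\widehat\otimes_L\pi^*\ar[r]\ar[d]^\theta&0\\
0\ar[r]&C\widehat\otimes\O[\rho]\ar[r]^-d&C\widehat\otimes\Omega^1[\rho]\ar[r]&(C\otimes M_\dR)\widehat\otimes_L\pi^*\ar[r]&0.}$$

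{\rm (ii) (\cite[th.~1.4]{DL})} The inverse image of $\ell\otimes\pi^*$ in $\Omega^1[\rho]$ is the dual of the space $\Pi(V_\ell)^{\rm an}$ of locally analytic vectors. Its map to $\ell\otimes\pi^*$ is the restriction to smooth vectors.

{\rm (iii) (\cite[th.~VII.11]{CD})} The $G$-bounded vectors of $(\Pi(V_\ell)^{\rm an})^*$ are the elements of $\Pi(V_\ell)^*$.
\end{theo}

\subsection{Invariants under $\Gamma$}
Put
$$W=(\pi^*)^\Gamma=\Hom_G(\pi,\CC),\qquad F=\Omega^1[\rho]^\Gamma=\Omega^1(X_{\Gamma,n})[\rho].$$

\begin{lemm}\label{inv}
{\rm (i)} $F$ injects into $M_\dR\otimes W$, and $\dim F=\dim W=(g-1)\dim\rho$.

{\rm (ii)} $H^1_{\text{\rm\'et}}(X_{\Gamma,n,C},\Q_p(1))[\rho]$ is the kernel of
$$X^+\otimes_LW\longrightarrow C\otimes\big((M_\dR\otimes W)/F\big).$$
\end{lemm}
\begin{proof}
The group $D^*$ acts on $\pi_0(Y_{n,C})$ through the reduced norm. So the $\rho$-part of $H^0$ vanishes, for $Y_{n,C}$ and for $X_{\Gamma,n,C}$, and the same holds for the dual of $\rho$. In particular $\O[\rho]^\Gamma=0$, which gives the injectivity. The Cartan--Leray spectral sequence also gives
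$$H^1(X_{\Gamma,n,C})[\rho]=H^1(Y_{n,C})[\rho]^\Gamma$$
for de Rham and for pro-\'etale cohomology.

The bundle on $X_\Gamma$ attached to $\rho$ has degree $0$, and neither it nor its dual has nonzero sections. By Riemann--Roch, $\dim F=(g-1)\dim\rho$, and $H^1_\dR(X_{\Gamma,n})[\rho]$ has twice this dimension. Since $Y_n$ is Stein, the bottom row of the diagram identifies this last space with $M_\dR\otimes W$. This proves (i).

The right-hand square of the diagram is cartesian, and it stays so on $\Gamma$-invariants. This proves (ii).
\end{proof}

There are no Hecke correspondences on $X_{\Gamma,n}$, but the ring $R$ can take their place.

\begin{lemm}\label{act}
{\rm (i)} $F$ is an $R$-submodule of $M_\dR\otimes W$.

{\rm (ii)} If $w\in W$ satisfies $\ell\otimes w\subset F$, then $R$ acts on $w$ through the point $V_\ell$.
\end{lemm}
\begin{proof}
Let $\mathscr F$ be a continuous Fr\'echet representation of $G$. A vector $v\in\mathscr F^\Gamma$ defines a continuous $G$-map
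$$\DD\to\mathscr F,\qquad\mu\mapsto\int_{\Gamma\backslash G}y^{-1}v\,d\mu(y).$$
This identifies $\mathscr F^\Gamma$ with $\Hom_G^{\rm cont}(\DD,\mathscr F)$; the inverse is evaluation at the Dirac mass of the base point. So $R$ acts on $\mathscr F^\Gamma$, functorially in $\mathscr F$. For $\mathscr F=\pi^*$ this is the action on $W$ induced by the action on $\CC$. Applying functoriality to $\Omega^1[\rho]\to M_\dR\otimes\pi^*$ gives (i).

In (ii), th.~\ref{CDN}\,(ii) shows that $w$ is the restriction of a $\Gamma$-invariant element of $(\Pi(V_\ell)^{\rm an})^*$. The $G$-orbit of this element is compact, hence bounded. So it belongs to $\Pi(V_\ell)^*$ by th.~\ref{CDN}\,(iii). In other words $w:\pi\to\CC$ extends to a continuous $G$-map $\Pi(V_\ell)\to\CC$, and the claim follows.
\end{proof}

\subsection{Proof of th.~\ref{jac}}
Decompose $W=\bigoplus W_x$ and $F=\bigoplus F_x$ into generalized eigenspaces for $R$. Then $F_x\subset M_\dR\otimes W_x$.

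For a given $x$, choose a line $\ell'$ with $V_{\ell'}\neq x$. By lemma~\ref{act}\,(ii), the map $F_x\to(M_\dR/\ell')\otimes W_x$ is injective. This holds for every $x$, and $\dim F=\dim W$, so all these maps are bijective. Choose a basis $m_1,m_2$ of $M_\dR$ with $m_2\in\ell'$. We obtain an endomorphism $A$ of $W_x$ such that
$$F_x=\{m_1\otimes w+m_2\otimes Aw,\ w\in W_x\}.$$

Suppose $W_x\neq0$. If $\lambda$ is an eigenvalue of $A$ and $\ell=L(m_1+\lambda m_2)$, then $x=V_\ell$ by lemma~\ref{act}\,(ii). So $x$ is a supercuspidal parameter, and $A$ has a single eigenvalue.

Choose a complete flag of $W_x$ stable under $A$. It filters the map
$$X^+\otimes W_x\to C\otimes\big((M_\dR\otimes W_x)/F_x\big),$$
and each graded piece is the surjection in \eqref{CF}. By the snake lemma, the kernel is a successive extension of $\dim W_x$ copies of $V_\ell$.

By lemma~\ref{inv}\,(ii), all the constituents of $H^1_{\text{\'et}}(X_{\Gamma,n,C},\Q_p(1))[\rho]$ are therefore of the form $V=V_\ell$. Choose $K$ with $\pi^K\neq0$. By lemma~\ref{smooth} and prop.~\ref{inter}, the multiplicity of $V$ is
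$$\dim W_V=\frac{e(Z_{\Gamma,V},N^K_V)}{\dim\pi^K}.$$
This depends on $\Gamma$ only through $Z_{\Gamma,V}$.

Finally, $W_V\neq0$ if and only if $\pi$ embeds in $\CC[\mathfrak m_V]$. By \eqref{eig}, this happens if and only if $Z_{\Gamma,V}$ is not a unit. \qed

\section{The periods of $X_\Gamma$}\label{S4}
It remains to prove th.~\ref{main}\,(i). The Galois representations concerned are reducible, so we use the ordinary part $\HH$ in place of $\mathscr M$.

\subsection{The ordinary zeta function}
Let $\HH_0$ be the summand of $\HH$ on which the roots of unity of $\Z_p^*$ act trivially. Put
$$Z^{\rm ord}_\Gamma=\det(X-U\mid\HH_0)\in\Lambda[X].$$
An element of $\Lambda$ is determined by its values at the characters of finite order. So $Z^{\rm ord}_\Gamma$ depends only on $\CC^\infty$, and it is the same for isospectral lattices.

Complete $\Lambda[X][1/p]$ at the trivial character of $\Q_p^*$, where $X$ stands for the value at $p$. We obtain $S=L[[s,t]]$, with universal character $\exp\circ\lambda$, where
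$$\lambda=s\,v_p+t\log.$$
Let $\mathfrak n$ be the maximal ideal of $S$.

\begin{prop}\label{GS}
There is $c\in L^*$ such that $Z^{\rm ord}_\Gamma\equiv c\det\lambda(Q)\pmod{\mathfrak n^{g+1}}$.
\end{prop}

We have $\det\lambda(Q)=\det v_p(Q)\cdot\det(s+t\LL_\Gamma)$. So the proposition shows that the leading form of $Z_\Gamma^{\rm ord}$ determines the characteristic polynomial of $\LL_\Gamma$, which is th.~\ref{main}\,(i).

\subsection{Proof of prop.~\ref{GS}}
Let $\mu$ be a $\Gamma$-invariant $L$-valued measure on $\mathbf P^1(\Q_p)$. Add its values on the balls attached to the oriented edges of the quotient of the Bruhat--Tits tree by $\Gamma$. Grouping the terms by edges, then by vertices, shows that $g-1$ times the total mass vanishes. So $\mu$ has total mass $0$.

We use the classical description of these measures (\cite{MD}, \cite[\S2]{Da}). There is an isomorphism $\delta\mapsto\mu_\delta$ from $\Gamma^{\rm ab}\otimes L$ onto their space, and for $\gamma,\delta\in\Gamma$ and any $z\in\Omega$ the period $Q(\gamma,\delta)$ is the multiplicative integral of $y\mapsto\frac{y-\gamma z}{y-z}$ against $\mu_\delta$.

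Put $\widehat\HH=\HH_0\otimes_{\Lambda[X]}S$, where $X$ acts by $U$. For $i=1,2$, let $I_i$ be the continuous induction of the universal character with values in $S/\mathfrak n^i$. By \eqref{adj} and Frobenius reciprocity, $\widehat\HH/\mathfrak n^i$ is the space of Hausdorff $\Gamma$-coinvariants of $I_i$. In particular $\widehat\HH/\mathfrak n$ is dual to the space of invariant measures, and it has dimension $g$.

The module $\widehat\HH$ is the cokernel of the square matrix $X-U$. Removing trivial summands, we see that it is also the cokernel of a matrix $\Psi\in\mathrm M_g(\mathfrak n)$ whose determinant is $Z_\Gamma^{\rm ord}$ times a unit. The linear parts of the $g$ columns of $\Psi$ span
$$\mathscr R=\operatorname{Ker}\big(\mathfrak n/\mathfrak n^2\otimes\widehat\HH/\mathfrak n\longrightarrow\widehat\HH/\mathfrak n^2\big).$$

We now exhibit $g$ independent elements of $\mathscr R$. Fix $z\in\Q_{p^2}-\Q_p$, and let $\mathrm N$ be the norm from $\Q_{p^2}$ to $\Q_p$. For a matrix $k\in\mathrm{GL}_2(\Q_p)$ with first row $(a,b)$, put
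$$\phi(k)=1+\lambda\big(\mathrm N(az+b)/\det k\big).$$
This is an element of $I_2$ which lifts the constant function $1\in I_1$.

For $\gamma\in\Gamma$, the element $\gamma\phi-\phi$ lies in $\mathfrak nI_2=\mathfrak n/\mathfrak n^2\otimes I_1$. In the coordinate $y=-b/a$ on $\mathbf P^1(\Q_p)$, it is the function
$$y\longmapsto\lambda\Big(\mathrm N\Big(\frac{y-\gamma z}{y-z}\Big)\Big)+\text{constant}.$$
It vanishes in the coinvariants of $I_2$, so it defines an element $r_\gamma\in\mathscr R$. Pairing with $\mu_\delta$ gives
$$\langle r_\gamma,\mu_\delta\rangle=2\lambda(Q(\gamma,\delta)).$$

Let $\gamma$ run through a free basis of $\Gamma$. Since $v_p(Q)$ is nondegenerate, the $g$ elements $r_\gamma$ are linearly independent. As $\dim\mathscr R\leq g$, they form a basis of $\mathscr R$, and so do the linear parts of the columns of $\Psi$. The linear part of $\Psi$ thus differs from $\lambda(Q)$ by invertible constant matrices. Taking determinants gives the result. \qed

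\end{document}
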